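# Linear Programming Decoding Is Within a Factor of Two of Every Convex Decoder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor of two, how much noise a convex relaxation can correct on a random low-density parity-check (LDPC) code of fixed rate and large average check degree $d_c$. The linear programming (LP) decoder of Feldman, Wainwright and Karger corrects a fraction $(1-o(1))/d_c$ of random bit flips. In the other direction, every linear or semidefinite relaxation that corrects a fraction $(2+o(1))/d_c$ has size exponential in the block length. The relaxation may be designed for the particular code, may use arbitrary auxiliary variables, and need not be symmetric. Earlier bounds for these codes applied to specific tightenings, such as redundant checks and lift-and-project hierarchies. It follows that message passing outperforms every subexponential convex decoder by a factor that grows without bound in the degree. The converse rests on a witness of decoding failure, which we call a pseudo-noise, and on an approximation theorem for square roots of noisy matrix-valued functions.

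## I. Introduction

Low-density parity-check codes [1] can be decoded by solving a linear program that relaxes maximum likelihood (ML) decoding [2]. This decoder has a feature that iterative decoders lack: whenever it outputs a codeword, it has also proved that no codeword is closer. The relaxation is loose, however. As the degrees of a random LDPC code grow at fixed rate, ML decoding approaches capacity, while the fraction of errors corrected by the LP tends to zero.

It is natural to ask whether a better relaxation would close this gap. The question was raised when LP decoding was introduced [2], and again in [6]. We answer it, for codes of large degree, for all linear and semidefinite relaxations at once.

### A. Previous work

Feldman et al. [3] proved that LP decoding corrects a constant fraction of adversarial errors on expanders. Daskalakis, Dimakis, Karp and Wainwright [4] analyzed random errors on the bit-degree-regular ensemble, and expressed the dual certificate as a hyperflow. Tree-based analyses by Koetter and Vontobel [5] and by Arora, Daskalakis and Steurer [6] gave much better constants. Vontobel and Koetter [7] showed that the LP threshold is at most $1/d_c$ when all checks have degree $d_c$. Feldman and Stein [10] achieved capacity by LP decoding, using expander codes with long component codes rather than random LDPC codes.

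Two kinds of tightening have been ruled out. Bazzi and Audah [8] showed that redundant checks do not raise the threshold of suitable expanders. The work closest to ours is that of Ghazi and Lee [9]. They showed that linearly many Sherali–Adams rounds correct at most about $1/d_c$ errors per bit on a random regular code. For $d_c=3\cdot2^i+3$, they showed that linearly many Lasserre rounds correct at most about $3/d_c$.

Lower bounds for unrestricted relaxations go back to Yannakakis [11] and Fiorini et al. [12]. Lee, Raghavendra and Steurer [14] treated semidefinite programs by replacing positive semidefinite factors with low-degree sums of squares, a strategy that we follow. Stronger size bounds were obtained by Kothari, Meka and Raghavendra [15] for linear programs, and recently by Kothari and Lin [16] and in [17] for semidefinite programs. These works concern constraint satisfaction problems and classical polytopes. In decoding, the code is fixed in advance, it has many local constraints, and the received word lies in an exponentially small part of the cube.

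### B. Our contributions

We work with the ensemble of [4] and prove two bounds. The first says that the standard LP corrects a fraction $(1-o(1))/d_c$ of random errors, which matches the obstruction of [7]. The second, which is the main result, says that no convex relaxation of size below $e^{\theta n}$ corrects a fraction $(2+o(1))/d_c$. Here $n$ is the block length and $\theta>0$ is a constant.

The exponential size bound has the right order, since the codeword polytope itself has a description of size $2^{O(n)}$. The converse holds for every sufficiently heavy error pattern, and for every factor graph that satisfies explicit sparsity conditions.

### C. Square roots of noisy functions

Our analytic tool is Theorem 3. It says that after any fixed amount of noise, a bounded positive semidefinite function on the cube is exponentially close to the square of a polynomial whose degree is an arbitrarily small fraction of $n$. The proof reveals the input through a sequence of weak observations, an idea taken from stochastic localization [19].

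Theorem 3 belongs to the line of work begun in [14]. We give a complete proof, but we have not compared it with the technical lemmas of [16], [17]. The novelty that we claim lies in the decoding theorems.

Section II defines the decoders. Section III states the results and describes the main steps. Section IV contains the proofs, apart from several lemmas that are proved in the appendix. Section V lists what remains open.

## II. Background and Problem Formulation

### A. Low-density parity-check codes

A factor graph has $n$ bits and $m$ checks, and $N(\cdot)$ denotes neighborhoods. We write bits as $\pm1$ and multiply vectors coordinatewise. For $I\subseteq[n]$, put $\chi_I(x)=\prod_{i\in I}x_i$. The code and its dual are
$$\mathcal C=\{c\in\{\pm1\}^n:\chi_{N(a)}(c)=1\text{ for all checks }a\},\qquad \mathcal C^\perp=\{I:\chi_I=1\text{ on }\mathcal C\}.$$
Sets are added by symmetric difference, so every dual word is a sum of checks.

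A uniformly random codeword $c$ is sent over the binary symmetric channel, which flips each bit independently with probability $\alpha$. Let $F$ be the set of flipped bits, and let $\gamma_i=-1$ on $F$ and $\gamma_i=1$ elsewhere. The received word is $y=c\gamma$. We extend Hamming distance to real vectors $x$ by
$$d(y,x)=\tfrac12\sum_i(1-y_ix_i).$$

### B. LP decoding

The LP decoder minimizes $d(y,\cdot)$ over the intersection of the convex hulls of the single-check codes. If $x$ is feasible, then $\omega_i=(1-c_ix_i)/2$ lies in the *fundamental cone* [2]:
$$\omega\ge0,\qquad \omega_i\le\sum_{j\in N(a)\setminus\{i\}}\omega_j\quad\text{for all checks $a$ and all } i\in N(a).\tag{1}$$
Also $d(y,x)-d(y,c)=\sum_i\gamma_i\omega_i$. Hence $c$ is the unique optimum if $\sum_i\gamma_i\omega_i>0$ for every nonzero $\omega$ satisfying (1).

### C. Convex decoders

Let $\mathbb S^r_+$ be the cone of real positive semidefinite $r\times r$ matrices. A *convex decoder of size $r$* is specified by a set
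$$\mathcal K=\pi(\mathbb S_+^r\cap\mathcal L)\supseteq\mathcal C,$$
where $\mathcal L$ is an affine space and $\pi$ is an affine map into $\mathbb R^n$. The decoder minimizes $d(y,\cdot)$ over $\mathcal K$. It *fails* if some point of $\mathcal K$ is strictly closer to $y$ than the transmitted codeword is.

Linear programs with $r$ inequalities correspond to diagonal matrices. The model therefore includes redundant checks, merged checks, state variables and all the usual hierarchies. We put no restriction on how $\mathcal K$ is found.

For matrices, $\langle A,B\rangle=\operatorname{tr}A^{\mathsf T}B$, the Frobenius norm is $|A|$, and the Schatten $p$-norm is $\|A\|_{(p)}$. For a random matrix, $\|G\|_s=(\mathbb E|G|^s)^{1/s}$. The noise operator $T_\rho$ on the uniform cube is defined by $T_\rho\chi_I=\rho^{|I|}\chi_I$.

## III. Main Result and Proof Outline

### A. Random code ensemble

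Fix a rate $R\in(0,1)$ and a bit degree $d_v$, and let $m=\lfloor(1-R)n\rfloor$. Each bit independently chooses a uniformly random set of $d_v$ checks. The average check degree tends to $d_c:=d_v/(1-R)$. All limits are taken as $n\to\infty$ with the degrees fixed.

### B. Statement of main result

**Theorem 1.** *Fix $R,\epsilon\in(0,1)$. For every sufficiently large $d_v$ there is $\theta>0$ such that the following hold.*

*(a) If $\alpha\le(1-\epsilon)/d_c$, the LP decoder succeeds with probability $1-o(1)$ over the code and the noise.*

*(b) With probability $1-o(1)$, the code has the following property. For every convex decoder of size at most $e^{\theta n}$, and every set $F$ of at least $(2+\epsilon)n/d_c$ flipped bits, the decoder fails for all but an $e^{-\theta n}$ fraction of the transmitted codewords.*

Message passing is known to reach the larger order $(\log d_c)/d_c$; see [1], [24]. The following version has a short proof, and makes the separation explicit on the same codes.

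**Corollary 1.** *For large $d_v$ and $3/d_c\le\alpha\le(\ln d_v)/(5d_c)$, every convex decoder of size at most $e^{\theta n}$ fails with probability $1-o(1)$. In the same range, the following procedure succeeds with probability $1-o(1)$: flip every received bit for which a majority of the checks are violated, and then apply the LP decoder.*

Part (b) of Theorem 1 follows from a statement about fixed graphs. For a set $T$ of checks, define its number of *collisions* by
$$\operatorname{col}(T)=\sum_{a\in T}|N(a)|-|N(T)|.$$

**Definition 1.** A factor graph is *$(\xi,\beta)$-sparse* if:

- (S1) every set $T$ of at most $\xi n$ checks has $\operatorname{col}(T)\le\frac54|T|$;
- (S2) every dual word of size at most $\beta n$ is a sum of at most $\xi n$ checks;
- (S3) every check has degree at most $\sqrt n$.

**Theorem 2.** *For every integer $k\ge2$ and all $\xi,\beta,\epsilon\in(0,1)$, there is $\theta>0$ such that the following holds for large $n$. Suppose that the factor graph is $(\xi,\beta)$-sparse, and that the number $\ell$ of checks of degree less than $k+5$ satisfies $2\ell+1\le\xi n$. If*
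$$|F|\ge 2n/k+2(k+1)\ell+\epsilon n,$$
*then every convex decoder of size at most $e^{\theta n}$ fails for all but an $e^{-\theta n}$ fraction of the transmitted codewords.*

### C. Outline of main steps

**1) Hyperflow witness.** For part (a), every check with exactly one flipped neighbor carries a fixed amount of hyperflow away from that neighbor. This satisfies the dual constraints with slack at all but a few bits. Expansion shows that those bits carry little of the weight of any vector in the cone.

**2) Pseudo-noise witness.** For part (b), we would like a sparse random vector $u$ such that $cu$ looks uniform to low-degree polynomials. It is enough for $u$ to exist as a pseudo-distribution, specified by its moments.

**Definition 2.** A *pseudo-noise of degree $D\ge1$* for $\mathcal C$ is a real function $\psi$ on the sets $I\subseteq[n]$ with $|I|\le D$, satisfying $\psi(\emptyset)=1$ and:

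- (P1) the matrix $(\psi(I\triangle J))_{|I|,|J|\le D/2}$ is positive semidefinite;
- (P2) $\sum_{I\in\Gamma}\psi(I)^2\le1$ for every coset $\Gamma$ of $\mathcal C^\perp$.

We set $\psi(I)=0$ for $|I|>D$. The *cost* of $\psi$ is
$$\operatorname{cost}(\psi)=\frac12\sum_{i=1}^n\Big(1-\psi(\{i\})^2+\sum_{I\in\{i\}+\mathcal C^\perp,\ I\ne\{i\}}\psi(I)^2\Big).$$
By (P2), each bit contributes a number between $0$ and $1$ to the cost.

**Proposition 1.** *For all $\delta,\epsilon\in(0,1)$ there is $\theta>0$ such that the following holds for large $n$. Let $\mathcal C$ be any linear code with a pseudo-noise $\psi$ of degree $\delta n$. If $|F|\ge\operatorname{cost}(\psi)+\epsilon n$, then every convex decoder of size at most $e^{\theta n}$ fails for all but an $e^{-\theta n}$ fraction of the transmitted codewords.*

**3) Low-degree square roots.** A decoder that succeeds yields two positive semidefinite functions on $\mathcal C$. We use $\psi$ to extend both to the whole cube. The extensions are nonnegative against low-degree squares, and the next theorem shows that they become almost positive semidefinite after a little noise. Their inner product then gives a contradiction.

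**Theorem 3.** *For all $\rho,\delta\in(0,1)$ there are $C,\theta_0>0$ with the following property. For all $n$ and $r$, and every $\Phi:\{\pm1\}^n\to\mathbb S_+^r$ with $\operatorname{tr}\Phi\le1$, there is a polynomial $S$ of degree at most $\delta n$, whose coefficients are matrices with $r$ columns, such that*
$$\|S^{\mathsf T}S-T_\rho\Phi\|_2\le C\sqrt r\,e^{-\theta_0n}.$$

**4) From sparsity to pseudo-noise.** The witness exists on sparse graphs, and random graphs are sparse.

**Proposition 2.** *Under the assumptions on the graph in Theorem 2, and for large $n$, the code has a pseudo-noise of degree $\delta n$ and cost at most $2n/k+2(k+1)\ell$. Here $\delta>0$ depends only on $k,\xi,\beta$.*

**Lemma 1.** *Fix $R,\eta\in(0,1)$. There is $a>0$ such that for all large $d_v$, and some $\beta=\beta(d_v)>0$, the following hold with probability $1-o(1)$:*

*(i) the graph is $(d_v^{-11},\beta)$-sparse;*

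*(ii) at most $e^{-ad_v}n$ checks have degree below $(1-\eta)d_c$;*

*(iii) every set $S$ of at most $2n/d_v^3$ bits has $|N(S)|\ge(1-\eta)d_v|S|$.*

Lemma 1 is proved in Appendix A. Theorem 2 is the combination of Propositions 1 and 2.

## IV. Proof of Theorem 1

### A. Merging square roots

Fix $q\ge2$ and let $p=q/(q-1)$. Let $\nu$ be a product measure on the cube with coordinate means $z_i\in(-1,1)$. It has the orthonormal basis
$$\chi^\nu_I=\prod_{i\in I}\frac{x_i-z_i}{\sqrt{1-z_i^2}}.$$
For a matrix-valued function $S=\sum_IS_I\chi_I^\nu$ and a weight $w\ge1$, place the blocks $w^{|I|/2}S_I$ side by side. Let $[S]_{\nu,w}$ be the Schatten $2p$-norm of the resulting matrix.

We need a trace inequality, proved in Appendix B.

**Lemma 2.** *Let $\Psi_+,\Psi_-\succeq0$, $\Psi=(\Psi_++\Psi_-)/2$ and $B=(\Psi_+^{1/2}-\Psi_-^{1/2})/2$. Then*
$$\|\Psi\|_{(p)}^p+(p-1)\|B^2\|_{(p)}^p\le\tfrac12\big(\|\Psi_+\|_{(p)}^p+\|\Psi_-\|_{(p)}^p\big).$$

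The next lemma averages out one weak observation of each coordinate. The price is a constant factor in the weight, and a factor in the norm that is exponentially close to one per coordinate as $q$ grows.

**Lemma 3.** *Let $w\ge1$, $W=e(1+2w)$ and $0\le\kappa_i\le(4ewq)^{-1/2}$. For $\zeta\in\{\pm1\}^n$, put*
$$K_\zeta(x)=\prod_i\big(1+\zeta_i\kappa_i(x_i-z_i)\big),\qquad \nu_\zeta=K_\zeta\nu .$$
*Given matrix-valued functions $S_\zeta$ with the same number of columns, there is a function $U$ such that, for uniform $\zeta$,*
$$U^{\mathsf T}U=\mathbb E_\zeta K_\zeta S_\zeta^{\mathsf T}S_\zeta,\qquad [U]_{\nu,w}^{2p}\le(1+2e^{-q})^{np/q}\,\mathbb E_\zeta[S_\zeta]_{\nu_\zeta,W}^{2p}.$$

*Proof.* First let $n=1$. Write $S_\zeta^0,S_\zeta^1$ for the two coefficients of $S_\zeta$ under $\nu_\zeta$, and put
$$\Psi_\zeta=(S_\zeta^0)^{\mathsf T}S_\zeta^0,\quad V_\zeta=(S_\zeta^1)^{\mathsf T}S_\zeta^1,\quad \Psi=\mathbb E_\zeta\Psi_\zeta,\quad V=\mathbb E_\zeta V_\zeta .$$
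Adding zero rows to $S_\zeta$, or multiplying it on the left by an orthogonal matrix, changes nothing in the statement. By the polar decomposition, we may thus assume that $S_\zeta^0$ is $\Psi_\zeta^{1/2}$ padded with zero rows. Write $S_\zeta^0=A+\zeta B$. Up to padding, $B$ is the matrix of Lemma 2.

Let $\pi_\pm(x)=K_\pm(x)/2$. For a pair of matrices $X=(X_+,X_-)$, define
$$J_x(X)=\begin{pmatrix}\pi_+X_++\pi_-X_-\\ \sqrt{\pi_+\pi_-}\,(X_+-X_-)\end{pmatrix}.$$
Then $J_x(X)^{\mathsf T}J_x(X)=\sum_\zeta\pi_\zeta X_\zeta^{\mathsf T}X_\zeta$. So $U(x)=J_x(S_+(x),S_-(x))$ has the required square.

Let $U^0,U^1$ be the coefficients of $U$ under $\nu$. We have
$$(U^0)^{\mathsf T}U^0\preceq\mathbb E_\nu U^{\mathsf T}U=\Psi+V.\tag{2}$$
To bound $U^1$, put $s=\kappa(x-z)$ and $\Delta_\zeta=S_\zeta-S_\zeta^0$. Then
$$U(x)-\begin{pmatrix}A\\B\end{pmatrix}=\begin{pmatrix}sB\\(\sqrt{1-s^2}-1)B\end{pmatrix}+J_x(\Delta).$$
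The Gram matrix of the first term on the right is $(2-2\sqrt{1-s^2})B^{\mathsf T}B\preceq2s^2B^{\mathsf T}B$, and $\mathbb E_\nu s^2\le\kappa^2$. The Gram matrix of the second term has mean $V$. The variance $(U^1)^{\mathsf T}U^1$ is at most the second moment of $U$ about any constant matrix. Therefore
$$(U^1)^{\mathsf T}U^1\preceq4\kappa^2B^{\mathsf T}B+2V.\tag{3}$$

By the triangle inequality, (2) and (3),
$$[U]_{\nu,w}^2=\|U^0(U^0)^{\mathsf T}+wU^1(U^1)^{\mathsf T}\|_{(p)}\le\|\Psi\|_{(p)}+(1+2w)\|V\|_{(p)}+4w\kappa^2\|B^{\mathsf T}B\|_{(p)}.$$
Hölder's inequality with the weights $(1,e^{-1},e^{-1})$ gives
$$[U]_{\nu,w}^{2p}\le(1+2e^{-q})^{p/q}\Big(\|\Psi\|_{(p)}^p+W^p\|V\|_{(p)}^p+(4ew\kappa^2)^p\|B^{\mathsf T}B\|_{(p)}^p\Big).$$
Here $(4ew\kappa^2)^p\le1/q\le p-1$. By Lemma 2 and convexity, the last bracket is at most
$$\mathbb E_\zeta\big(\|\Psi_\zeta\|_{(p)}^p+\|WV_\zeta\|_{(p)}^p\big).$$
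The matrices $\Psi_\zeta$ and $WV_\zeta$ are the diagonal blocks of the Gram matrix of $(S_\zeta^0,\sqrt WS^1_\zeta)$. Deleting off-diagonal blocks does not increase a Schatten norm, so this expression is at most $\mathbb E_\zeta[S_\zeta]^{2p}_{\nu_\zeta,W}$. This proves the case $n=1$.

For general $n$, remove $\zeta_1,\dots,\zeta_n$ in turn. At step $i$, fix $\zeta_{i+1},\dots,\zeta_n$. Coordinates before $i$ carry the measure $\nu$ and the weight $w$, and coordinates after $i$ carry $\nu_\zeta$ and $W$. Expand in all coordinates other than $i$, whose bases do not depend on $\zeta_i$, and place the weighted coefficients side by side.

This gives two matrix-valued functions of $x_i$, one for each value of $\zeta_i$. The original functions are recovered from them by multiplying on the right by the same matrix of basis functions. Apply the case $n=1$, and multiply its output by that matrix. Each step averages out one $\zeta_i$ and costs one factor $(1+2e^{-q})^{p/q}$. ∎

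### B. Proof of Theorem 3

**Constants.** Choose $b\in(\sqrt\rho,1)$. There is $H=H(b)\ge1$ such that $\|G\|_4\le H^j\|G\|_2$ for every polynomial $G$ of degree at most $j$, under every product measure with means in $[-b,b]$. For scalar polynomials this is hypercontractivity [21, Theorem 10.21]. The matrix case follows by Minkowski's inequality. Put
$$w=e^3H^2,\quad W=e(1+2w),\quad L=\ln W,$$
$$q_j=\max\{2,\ln(2/\delta)\}+j\ln(2L),\qquad \kappa_j=(4ewq_j)^{-1/2}.$$
The series $\sum_j\kappa_j^2$ diverges. Fix $h$ such that $\sum_{j\le h}\kappa_j^2\ge1/(b^2-\rho)$.

**The observations.** Let $\zeta^1,\dots,\zeta^h$ be independent uniform points of the cube. In each coordinate, define a martingale by
$$z_i^0=0,\qquad z_i^j=z_i^{j-1}+\zeta_i^j\kappa_j\big(b^2-(z_i^{j-1})^2\big).$$
It stays in $(-b,b)$ because $\kappa_j<1/2$. The numbers $v_j=\mathbb E[b^2-(z_i^j)^2]$ satisfy $v_j\le v_{j-1}-\kappa_j^2v_{j-1}^2$. Hence $1/v_j\ge1/v_{j-1}+\kappa_j^2$, and so $\rho':=\mathbb E(z_i^h)^2\ge\rho$. Replacing $\Phi$ by $T_{\rho/\rho'}\Phi$, it suffices to approximate $T_{\rho'}\Phi$.

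Given all the $\zeta^j$, draw $x$ and $x'$ independently from the product measure with means $z^h$. Both are uniform, and they have correlation $\rho'$ in each coordinate. Define
$$P_j=\mathbb E[\Phi(x')\mid x,\zeta^1,\dots,\zeta^j].$$
Then $P_0=T_{\rho'}\Phi(x)$, the matrix $P_h$ does not depend on $x$, and $|P_j|\le1$.

Given $\zeta^{<j}=(\zeta^1,\dots,\zeta^{j-1})$, the law of $x$ is the product measure $\nu$ with means $z=z^{j-1}$. Conditioning also on $\zeta^j=\zeta$ gives the measure $\nu_\zeta$ of Lemma 3, with coordinate parameters $\kappa_j(b^2-z_i^2)/(1-z_i^2)\le\kappa_j$. By Bayes' rule, $P_{j-1}=\mathbb E_\zeta K_\zeta P_j$.

**The induction.** Put $t=\delta n/(2hL^h)$ and $\eta=2\sqrt r\,e^{-t}$, and define
$$D_h=0,\qquad D_{j-1}=LD_j+ne^{-q_j}+t .$$
Then $D_0=\sum_{j=1}^hL^{j-1}(ne^{-q_j}+t)\le\delta n$. We construct polynomials $S_j$ in $x$ of degree at most $D_j$, depending on $\zeta^{\le j}$, such that
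$$\mathbb E\big[|S_j|^2\mid\zeta^{\le j}\big]\le1,\qquad \varepsilon_j:=\|S_j^{\mathsf T}S_j-P_j\|_2\le(1+(h-j)\eta)^2-1.\tag{4}$$
Start with $S_h=P_h^{1/2}$.

Given $S_j$, fix $\zeta^{<j}$ and apply Lemma 3 with $q=q_j$. The Schatten $2p$-norm is at most the Frobenius norm, so $[S_j]^2_{\nu_\zeta,W}\le W^{D_j}$. The resulting $U$ therefore satisfies
$$[U]_{\nu,w}^2\le W^{D_j}\exp(ne^{-q}).$$
Let $U^{=u}$ be the part of $U$ of degree $u$ in the basis of $\nu$. Its coefficients have $r\binom nu$ columns in total, and $\binom nu\le e^{qu}\exp(ne^{-q})$. Hölder's inequality for singular values gives, with norms taken under $\nu$,
$$w^u\|U^{=u}\|_2^2\le\Big(r\tbinom nu\Big)^{1/q}[U]^2_{\nu,w}\le r\,e^uW^{D_j}\exp(2ne^{-q}).$$
By the choice of $w$,
$$\|U^{=u}\|_4\le\sqrt r\,\exp(-u+LD_j+ne^{-q}).$$

Let $S_{j-1}$ be the part of $U$ of degree at most $D_{j-1}$, and let $\Delta=U-S_{j-1}$. Summing over $u>D_{j-1}$ gives $\|\Delta\|_4\le\eta$, for every value of $\zeta^{<j}$. Truncation decreases the $L^2$ norm and $\mathbb E_\nu|U|^2\le1$, so the first part of (4) is preserved.

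For the second part, Jensen's inequality gives $\|U^{\mathsf T}U-P_{j-1}\|_2\le\varepsilon_j$, and hence $\|U^{\mathsf T}U\|_2\le1+\varepsilon_j$. Moreover,
$$U^{\mathsf T}U-S_{j-1}^{\mathsf T}S_{j-1}=U^{\mathsf T}\Delta+\Delta^{\mathsf T}U-\Delta^{\mathsf T}\Delta,\qquad |U^{\mathsf T}\Delta|\le|U^{\mathsf T}U|^{1/2}|\Delta|.$$
By Cauchy–Schwarz, $\varepsilon_{j-1}\le\varepsilon_j+2\eta\sqrt{1+\varepsilon_j}+\eta^2$. Equivalently, $\sqrt{1+\varepsilon_{j-1}}\le\sqrt{1+\varepsilon_j}+\eta$, which completes the induction.

If $h\eta\le1$, then $S=S_0$ has error at most $3h\eta$. Otherwise $S=0$ does. This proves the theorem with $C=6h$ and $\theta_0=\delta/(2hL^h)$. ∎

### C. From square roots to decoding failure

We now prove Proposition 1. For a matrix-valued function $M$ on $\mathcal C$, put
$$\widehat M(I)=\mathbb E_{c\in\mathcal C}M(c)\chi_I(c),\qquad M^\sharp(x)=\sum_I\psi(I)\widehat M(I)\chi_I(x).$$
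The coefficient $\widehat M(I)$ depends only on the coset of $I$. Parseval's identity on $\mathcal C$ and (P2) give $\|M^\sharp\|_2\le\|M\|_2$, where the left norm is over the cube and the right norm is over the code.

For a symmetric matrix $G$, write $G=G_+-G_-$ for its decomposition into positive and negative parts.

**Lemma 4.** *For $\rho\in(0,1)$ there are $C_1,\theta_1>0$, depending only on $\rho$ and $\delta$, such that every $M:\mathcal C\to\mathbb S_+^r$ satisfies*
$$\|(T_\rho M^\sharp)_-\|_2\le C_1re^{-\theta_1n}\|M\|_2 .$$

*Proof.* Let $S=\sum_IS_I\chi_I$ have degree at most $\delta n/2$. By (P1),
$$\mathbb E_x\langle M^\sharp,S^{\mathsf T}S\rangle=\mathbb E_c\sum_{I,J}\psi(I\triangle J)\big\langle\chi_I(c)S_IM(c)^{1/2},\ \chi_J(c)S_JM(c)^{1/2}\big\rangle\ge0 .$$
Put $G=T_\rho M^\sharp$, and let $\Phi(x)$ be $1/r$ times the projection onto the negative eigenspace of $G(x)$. Apply Theorem 3 to $\Phi$, with $\delta/2$ in place of $\delta$. We obtain
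$$\|G_-\|_1\le\mathbb E\operatorname{tr}G_-=-r\,\mathbb E\langle M^\sharp,T_\rho\Phi\rangle\le Cr^{3/2}e^{-\theta_0n}\|M\|_2 .$$

For $s=1+\rho^{-2}>2$, the Bonami–Beckner inequality [21] and Minkowski's inequality give $\|G_-\|_s\le\|G\|_s\le\|M^\sharp\|_2\le\|M\|_2$. Finally, Hölder's inequality gives
$$\|G_-\|_2\le\|G_-\|_1^{\vartheta}\|G_-\|_s^{1-\vartheta},\qquad \vartheta=\frac{s-2}{2(s-1)}\in(0,1/2).\qquad∎$$

The next lemma is the factorization theorem of [11], [12], [13], with a rescaling in the spirit of [23]. Appendix C gives the proof.

**Lemma 5.** *Let $\mathcal K$ have size $r$, let $v\ge0$, and put*
$$Y=\{c\in\mathcal C:d(c\gamma,x)\ge v\text{ for all }x\in\mathcal K\}.$$
*There are $\Lambda,M:\mathcal C\to\mathbb S_+^{r+1}$ with $\operatorname{tr}\Lambda\le n$ and $\operatorname{tr}M\le r+1$, such that*
$$\langle\Lambda(c),M(c')\rangle=1_Y(c)\big(d(c\gamma,c')-v\big)\qquad\text{for all }c,c'\in\mathcal C.$$

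Take $v=\operatorname{cost}(\psi)+\epsilon n$ and $\rho^2=1-\epsilon$. Since $|F|\ge v$, every codeword on which the decoder does not fail belongs to $Y$. Let $\mathbb P(Y)$ be the fraction of codewords in $Y$, and consider
$$Z=\mathbb E_x\big\langle T_\rho\Lambda^\sharp(x),\,T_\rho M^\sharp(\gamma x)\big\rangle .$$
The inner product of two positive semidefinite matrices is nonnegative. Splitting both arguments into positive and negative parts, Lemma 4 therefore gives
$$Z\ge-2C_1n(r+1)^2e^{-\theta_1n}.\tag{5}$$

We can also compute $Z$ exactly. Orthogonality gives
$$Z=\sum_I\rho^{2|I|}\psi(I)^2\chi_I(\gamma)\,\langle\widehat\Lambda(I),\widehat M(I)\rangle .$$
Substitute $d(c\gamma,c')=n/2-\frac12\sum_i\gamma_ic_ic'_i$ in Lemma 5. Averaging first over $c'$ and then over $c$,
$$\langle\widehat\Lambda(I),\widehat M(I)\rangle=\mathbb P(Y)\Big[\big(\tfrac n2-v\big)1_{\{I\in\mathcal C^\perp\}}-\tfrac12\sum_i\gamma_i1_{\{I\in\{i\}+\mathcal C^\perp\}}\Big].$$
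By (P2), $\psi$ vanishes on the nonempty dual words. In the coset of $\{i\}$, separate the term $I=\{i\}$ and bound the others in absolute value. This yields
$$Z\le\mathbb P(Y)\Big[\operatorname{cost}(\psi)+\tfrac12(1-\rho^2)n-v\Big]=-\tfrac12\epsilon n\,\mathbb P(Y).\tag{6}$$

Together, (5) and (6) give $\mathbb P(Y)\le4C_1\epsilon^{-1}(r+1)^2e^{-\theta_1n}$. Proposition 1 follows with $\theta=\theta_1/4$. ∎

### D. Constructing the pseudo-noise

We now prove Proposition 2. The construction combines the alphabet enlargement of Ghazi and Lee [9] with a uniformly random syndrome. A distribution on $\{0,\dots,k-1\}^t$ is *pairwise uniform* if every two coordinates are independent and uniform. The following lemma, a variant of a construction in [9], is proved in Appendix D.

**Lemma 6.** *If $t\ge k+2$, then for each parity there is a pairwise uniform distribution on $\{0,\dots,k-1\}^t$ under which the number of zeros always has that parity.*

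We use the sum-of-squares lower bound of Kothari, Mori, O'Donnell and Witmer in the following form.

**Fact** ([18], with their parameters $\tau=3$ and $\zeta=1/2$). *There is $a_0>0$ such that the following holds. Consider constraints on $n$ variables over an alphabet of size $k$, and let $\sigma\le n$. Suppose that every set $T$ of at most $\sigma$ constraints has $\operatorname{col}(T)\le\frac54|T|$. Suppose that each constraint $a$ has arity between $3$ and $a_0\sigma$, and carries a pairwise uniform distribution $\mu_a$. Then there is a linear functional $\widetilde{\mathbb E}$, on the span of the functions of at most $a_0\sigma$ variables, such that:*

- *$\widetilde{\mathbb E}1=1$, and each single variable is uniform under $\widetilde{\mathbb E}$;*
- *$\widetilde{\mathbb E}f^2\ge0$ if $f$ is a sum of functions of at most $a_0\sigma/2$ variables each;*
- *$\widetilde{\mathbb E}f=0$ if $f$ depends on at most $a_0\sigma$ variables, including those of a constraint $a$, and vanishes whenever the variables of $a$ lie in the support of $\mu_a$.*

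The collision bound implies the plausibility assumption of [18]. Single variables are uniform because, under this bound, their closures contain no constraint.

**Removing light checks.** Start with $T_*=\emptyset$. As long as some check outside $T_*$ has at most $k+1$ bits outside $N(T_*)$, add it to $T_*$. Every added check of degree at least $k+5$ creates at least four collisions. If $|T_*|$ reached $2\ell+1$, we would have
$$\operatorname{col}(T_*)\ge4(\ell+1)>\tfrac54(2\ell+1),$$
contrary to (S1). Thus the process stops with $|T_*|\le2\ell$, and $B=N(T_*)$ has at most $2(k+1)\ell$ bits. Every remaining check has at least $k+2$ bits in $N'(a):=N(a)\setminus B$.

**The moments.** Choose independent uniform signs $s_a$ for the checks $a\notin T_*$. Give each bit a variable $g_i\in\{0,\dots,k-1\}$. Set $u_i=-1$ if $g_i=0$, and $u_i=1$ otherwise. Lemma 6 provides a pairwise uniform distribution on the variables of $N'(a)$ under which $\chi_{N'(a)}(u)=s_a$.

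Let $\widetilde{\mathbb E}_s$ be the functional given by the Fact with $\sigma=\xi n$. It applies by (S1) and (S3). Put $\delta=\min\{a_0\xi/13,\beta/2\}$ and $D=\delta n$. For $|I|\le D$, define
$$\psi(I)=1_{\{I\cap B=\emptyset\}}\ \mathbb E_s\widetilde{\mathbb E}_s\chi_I(u).$$
These are the moments obtained after replacing the coordinates of $u$ in $B$ by independent uniform signs. Hence (P1) holds.

**Property (P2).** Let $I_0$ and $I$ be sets of size at most $D$ that avoid $B$ and lie in the same coset. By (S2), $I_0\triangle I$ is a sum of at most $\xi n$ checks. Discarding the checks in $T_*$ and the bits in $B$, we can write it as the sum of the sets $N'(a)$ over some $T=T(I)$ with $|T|\le\xi n$.

Put $E=\sum_{a\in T}|N'(a)|$, so that $E\ge3|T|$. By (S1), at least $E-\frac52|T|\ge E/6$ bits occur in exactly one of these sets. They all lie in $I_0\triangle I$, so $E\le12D$. We can therefore pass from $I_0$ to $I$ one check at a time, involving at most $13D$ variables in all. The last property in the Fact gives
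$$\widetilde{\mathbb E}_s\chi_I(u)=\Big(\prod_{a\in T(I)}s_a\Big)\widetilde{\mathbb E}_s\chi_{I_0}(u).\tag{7}$$

Distinct sets $I$ have distinct sets $T(I)$. Thus the numbers $\psi(I)$ in this coset are distinct Fourier coefficients of the function $s\mapsto\widetilde{\mathbb E}_s\chi_{I_0}(u)$. That function is bounded by $1$ in absolute value, because $\widetilde{\mathbb E}_s(1\pm\chi_{I_0})^2\ge0$. Bessel's inequality proves (P2).

**The cost.** If $i\notin B$, then $\widetilde{\mathbb E}_su_i=1-2/k$ for every $s$. By (7), $\psi$ vanishes on every other member of the coset of $\{i\}$. Such a bit contributes $\frac12(1-(1-2/k)^2)\le2/k$ to the cost. Each bit in $B$ contributes at most $1$. This proves Proposition 2, and hence Theorem 2. ∎

### E. Constructing the hyperflow

Write $\omega(S)=\sum_{i\in S}\omega_i$. The following lemma adapts an argument of Berinde et al. [20], and is proved in Appendix E.

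**Lemma 7.** *Suppose that Lemma 1(iii) holds with $\eta<1/2$. Then every $\omega$ satisfying (1), and every set $S$ of at most $n/d_v^3$ bits, satisfy*
$$\omega(S)\le\frac{2\eta}{1-2\eta}\,\omega([n]).$$

We prove Theorem 1(a). Unflipping a bit can only increase $\sum_i\gamma_i\omega_i$, so we may take $\alpha=\lambda/d_c$ with $\lambda=1-\epsilon$.

Call a check *active* if it has exactly one flipped neighbor, and let $A_i$ count the active checks of bit $i$. Apply (1) to every active check and its flipped neighbor. Summing these inequalities with a weight $\tau>0$ gives
$$\sum_i\gamma_i\omega_i\ge\sum_{i\in F}(\tau A_i-1)\omega_i+\sum_{i\notin F}(1-\tau A_i)\omega_i.\tag{8}$$
This is the hyperflow of [4] in which each active check carries $\tau$ units.

As $n\to\infty$, the numbers of other flipped bits in the checks of a given bit become independent Poisson variables of mean $\lambda$. So $A_i$ converges in law to $\operatorname{Bin}(d_v,e^{-\lambda})$ for a flipped bit, and to $\operatorname{Bin}(d_v,\lambda e^{-\lambda})$ for an unflipped bit. Choose
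$$\tau=\frac{2e^\lambda}{(1+\lambda)d_v}.$$
Both kinds of coefficient in (8) then have limiting mean $2g$, where $g=\frac{1-\lambda}{2(1+\lambda)}\in(0,1)$. Every coefficient is at least $-2$, since $\tau d_v\le e$.

By Hoeffding's inequality, the limiting probability that a coefficient is below $g$ is exponentially small in $d_v$. The depth-two neighborhoods of two distinct bits are asymptotically independent. By Chebyshev's inequality, for large $d_v$ the set $S$ of bits with coefficient below $g$ has size at most $n/d_v^3$, with probability $1-o(1)$.

Choose $\eta$ so that $2\eta/(1-2\eta)<g/3$. Then (8) and Lemma 7 give
$$\sum_i\gamma_i\omega_i\ge g\,\omega([n])-3\,\omega(S)>0$$
for every nonzero $\omega$ in the cone. ∎

### F. Completing the bound

For Theorem 1(b), choose $\eta>0$ small in terms of $\epsilon$, and put $k=\lfloor(1-2\eta)d_c\rfloor$. For large $d_v$ we have $k+5\le(1-\eta)d_c$. By Lemma 1, with probability $1-o(1)$ the assumptions of Theorem 2 hold with $\xi=d_v^{-11}$ and $\ell\le e^{-ad_v}n$. Moreover,
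$$2n/k+2(k+1)\ell\le(2+\epsilon/2)\,n/d_c .$$
Apply Theorem 2 with $\epsilon/(2d_c)$ in place of $\epsilon$. ∎

The first statement of Corollary 1 follows from Theorem 1(b) with $\epsilon=1/2$. For the second, put $\lambda=\alpha d_c\le\frac15\ln d_v$. In the limit, the checks of a bit are violated independently. The probability of violation is $(1+e^{-2\lambda})/2$ if the bit is flipped, and $(1-e^{-2\lambda})/2$ otherwise.

By Hoeffding's inequality, the vote leaves a bit wrong with limiting probability at most
$$\exp(-d_ve^{-4\lambda}/2)\le\exp(-d_v^{1/5}/2).$$
As above, with probability $1-o(1)$ at most $n/d_v^3$ errors remain. By Lemma 7 with $\eta=1/8$, the LP decoder corrects every such pattern. ∎

## V. Conclusion

On random LDPC codes of large degree, no convex relaxation of subexponential size improves the LP threshold by more than a factor $2+o(1)$. In particular, none approaches ML decoding, and none matches a single round of majority voting followed by the LP. A substantial improvement must change the code, as in [10], or go beyond a single relaxation with the Hamming objective.

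Three limitations remain. The factor of two arises because the pseudo-noise is used twice, once for the transmitted codeword and once for its competitor, and we do not know whether it can be removed. Our bounds give nothing useful at small degrees such as $(d_v,d_c)=(3,6)$, where it is natural to ask whether any convex decoder can pass the belief propagation threshold. Finally, the exponent $\theta$ is extremely small, so the converse is an asymptotic statement.

## Appendix

### A. Proof of Lemma 1

Write $d=d_v$ and $\xi=d^{-11}$. Implied constants may depend on $R$ and $\eta$.

**(S1).** Fix a set $T$ of $s\le\xi n$ checks. Then $\operatorname{col}(T)=\sum_i(J_i-1)_+$, where the variables $J_i=|N(i)\cap T|$ are independent and $\mathbb P(J_i\ge j)\le(ds/m)^j/j!$.

Take $\lambda=m^2/(nd^2s)$. For large $d$ we have $\lambda\ge1$ and $\lambda ds/m\le1$. Therefore
$$\mathbb E\lambda^{(J_i-1)_+}\le1+\lambda(ds/m)^2=1+s/n .$$
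By Markov's inequality and a union bound, some set of size $s$ violates (S1) with probability at most
$$\binom ms e^s\lambda^{-5s/4}\le\big[O(d^{5/2})(s/m)^{1/4}\big]^s .$$
For large $d$ the bracket is at most $1/2$, and for fixed $s$ it tends to zero. The sum over $s$ is therefore $o(1)$.

**(S2).** We use a first-moment estimate of the kind in [25]. Fix $T$ with $|T|=xm$ and $x\ge\xi$. If $d$ is even, the sum of all checks is empty, so we may assume $x\le1/2$.

Each bit lies in the sum of $T$ independently, with probability $\frac12(1-(1-2x)^d)+O(1/m)$. Let $h_2$ denote binary entropy, and put
$$f(x)=(1-R)h_2(x)+\log_2\frac{1+(1-2x)_+^d}{2}.$$
The expected number of sets of this size whose sum has at most $\beta n$ bits is at most $2^{n(f(x)+h_2(\beta)+\beta+o(1))}$. For large $d$, the function $f$ is negative on $[\xi,1]$:

- On $[\xi,1/d]$, we have $(1-2x)^d\le1-0.8xd$, so $f(x)\le O(x\log d)-0.4xd$.
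- On $[1/d,1/\sqrt d]$, the logarithm is below $-0.8$ and $h_2(x)$ is uniformly small.
- On $[1/\sqrt d,1]$, we have $f(x)\le-R+O(e^{-2\sqrt d})$.

By compactness, a small enough $\beta>0$ makes the total expectation $o(1)$.

**(S3) and (ii).** Each check degree has law $\operatorname{Bin}(n,d/m)$. Chernoff bounds give (S3), and show that the expected number of checks in (ii) is $e^{-\Omega(d)}n$. Changing the neighborhood of one bit changes that number by at most $2d$. The bounded-differences inequality now gives (ii).

**(iii).** Expose the $ds$ edges of a set of $s\le2n/d^3$ bits one at a time. Each edge meets a previously seen check with conditional probability at most $ds/m$. So some set of size $s$ violates (iii) with probability at most
$$\Big[\frac{en}s\Big(\frac{eds}{\eta m}\Big)^{\eta d}\Big]^s\le\big[e(s/n)^{\eta d/2-1}\big]^s$$
for large $d$. The sum over $s$ is $o(1)$. ∎

### B. Proof of Lemma 2

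For $a,b\ge0$ and $1<p\le2$,
$$a^p-b^p-pb^{p-1}(a-b)\ge(p-1)(a^{p/2}-b^{p/2})^2.\tag{9}$$
This is clear for $b=0$. For $b=1$ it reads $(2-p)a^p+2(p-1)a^{p/2}\ge pa$, which is the weighted arithmetic–geometric mean inequality. The general case follows by scaling.

As in the proof of Klein's inequality, apply (9) to each eigenvalue $a$ of $\Psi_\zeta$ and each eigenvalue $b$ of $\Psi$. Multiply by the squared inner product of the corresponding eigenvectors, and sum. This gives
$$\operatorname{tr}\big[\Psi_\zeta^p-\Psi^p-p\Psi^{p-1}(\Psi_\zeta-\Psi)\big]\ge(p-1)\,|\Psi_\zeta^{p/2}-\Psi^{p/2}|^2 .$$
The linear term disappears on averaging over $\zeta$, and so
$$\mathbb E_\zeta\operatorname{tr}\Psi_\zeta^p-\operatorname{tr}\Psi^p\ge\frac{p-1}4\,|\Psi_+^{p/2}-\Psi_-^{p/2}|^2 .$$

For $X,X'\succeq0$ and $0<t\le1$, the inequality of Birman, Koplienko and Solomyak states that every unitarily invariant norm of $X^t-(X')^t$ is at most the same norm of $((X-X')^2)^{t/2}$; see [22, Theorem X.1.3]. Take $t=1/p$, $X=\Psi_+^{p/2}$ and $X'=\Psi_-^{p/2}$, with the Schatten $2p$-norm. We obtain
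$$4^p\|B^2\|_{(p)}^p=\|\Psi_+^{1/2}-\Psi_-^{1/2}\|_{(2p)}^{2p}\le|\Psi_+^{p/2}-\Psi_-^{p/2}|^2 .$$
Since $4^p\ge4$, the lemma follows. ∎

### C. Proof of Lemma 5

For each codeword $c'$, choose a preimage $X(c')\in\mathbb S_+^r\cap\mathcal L$. Restrict all matrices to the span of the ranges of the $X(c')$, and replace $\mathcal L$ by their affine hull. This can only shrink $\mathcal K$, and it makes the average of the $X(c')$ strictly feasible.

For $c\in Y$, the affine function $X\mapsto d(c\gamma,\pi(X))-v$ is nonnegative on the feasible set. By strong duality, it equals $\langle\Lambda_0(c),X\rangle+\lambda_0(c)$ on the affine hull, for some $\Lambda_0(c)\succeq0$ and $\lambda_0(c)\ge0$. Put
$$M(c')=X(c')\oplus1,\qquad \Lambda(c)=\Lambda_0(c)\oplus\lambda_0(c),$$
and set $\Lambda=0$ outside $Y$. This gives the required identity.

Let $\overline M$ maximize the determinant over the convex hull of the matrices $M(c')$. It is positive definite, and first-order optimality gives $\operatorname{tr}(\overline M^{-1}M(c'))\le r+1$. Also
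$$\langle\Lambda(c),\overline M\rangle\le\max_{c'}\langle\Lambda(c),M(c')\rangle\le n .$$
Replace $M$ by $\overline M^{-1/2}M\overline M^{-1/2}$ and $\Lambda$ by $\overline M^{1/2}\Lambda\overline M^{1/2}$, and pad with zeros if necessary. ∎

### D. Proof of Lemma 6

Put $\lambda=t/k$. We first find a random integer $Z\in[0,t]$ of the prescribed parity, with mean $\lambda$ and variance $\lambda(1-1/k)$.

The law with mean $\lambda$ on two consecutive integers of that parity has variance at most $1$. The law with mean $\lambda$ on the smallest and largest admissible integers has variance at least $(\lambda-1)(t-1-\lambda)$. For $t\ge k+2$,
$$1\le\lambda(1-1/k)\le(\lambda-1)(t-1-\lambda).$$
The first inequality is $t(k-1)\ge k^2$. The second is $1-1/k\le(t-k)(1-1/k-1/t)$. A mixture of the two laws therefore has the required variance.

Now place zeros on a uniformly random set of $Z$ coordinates, and put independent uniform nonzero symbols elsewhere. A given coordinate is zero with probability $1/k$. Two given coordinates are both zero with probability
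$$\frac{\mathbb E\,Z(Z-1)}{t(t-1)}=\frac1{k^2}.$$
Hence the distribution is pairwise uniform. ∎

### E. Proof of Lemma 7

Put $s=\lfloor n/d_v^3\rfloor$. Order the bits by decreasing $\omega_i$, and cut them into consecutive blocks $S_0,S_1,\dots$ of size $s$, the last possibly shorter. It suffices to bound $\omega(S_0)$.

Give each edge the weight of its bit. At each check, call the edge to its earliest bit the *leading* edge. Let $X$ be the total weight of the nonleading edges from $S_0$. Let $X'$ be the total weight of the edges from outside $S_0$ into $N(S_0)$. Summing (1) over the leading edges of the checks in $N(S_0)$ gives
$$d_v\,\omega(S_0)-X\le X+X'.$$

For $j\le s$, expansion shows that the first $j$ bits have at most $\eta d_vj$ nonleading edges. Summation by parts gives $X\le\eta d_v\,\omega(S_0)$.

For $j\ge1$, expansion of $S_0\cup S_j$ shows that at most $2\eta d_vs$ edges go from $S_j$ into $N(S_0)$. Each has weight at most $\omega(S_{j-1})/s$. Hence $X'\le2\eta d_v\,\omega([n])$.

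Combining the three inequalities gives $(1-2\eta)\,\omega(S_0)\le2\eta\,\omega([n])$. ∎
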